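\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{i\partial\bar\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{DEFIN}[THM]{Definition}

\begin{document}
\title{Griffiths positivity of ample torus equivariant vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Griffiths' conjecture for toric vector bundles: every ample toric vector bundle on a smooth projective toric variety has a Hermitian metric of positive curvature. More generally, an ample torus equivariant bundle on a smooth projective variety is Griffiths positive if and only if its restriction to the fixed locus is, and the same holds for dual Nakano positivity. When the fixed locus has dimension at most one, ampleness, Griffiths positivity and dual Nakano positivity are therefore equivalent.
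\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Positivity of a vector bundle on a complex projective manifold can be defined algebraically, through ampleness, or analytically, through the curvature of a Hermitian metric. For line bundles the two notions agree by Kodaira's theorem. In higher rank, Griffiths \cite{Gr} showed that positive curvature implies ampleness and asked for the converse. The converse statement is known as \emph{Griffiths' conjecture}.

On curves the conjecture was proved by Umemura \cite{Um} and by Campana and Flenner \cite{CF}. In any dimension, if $E$ is ample then the twisted bundle $E\otimes\det E$ is positively curved \cite{Be, MT, LSY}. Demailly \cite{De} proposed a system of differential equations for producing a metric on $E$ itself.

Toric vector bundles, classified by Klyachko \cite{Kl}, are a standard testing ground for such questions. Hering, Musta\c{t}\u{a} and Payne \cite{HMP} showed that their ampleness is detected on invariant curves, and that a nef toric bundle has a section which is nonzero at any prescribed point. However, Di Rocco, Jabbusch and Smith \cite{DJS} found ample toric bundles that are not globally generated. So even in this class one cannot obtain the metric by writing $E$ as a quotient of a sum of ample line bundles.

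In this paper we prove Griffiths' conjecture for toric vector bundles of any rank and in any dimension. The proof does not use a dense orbit, and it reduces the question for any torus equivariant bundle to the fixed locus. We make no claim about bundles without symmetry. The consequences include the following.
\begin{itemize}
\item The conjecture holds for torus equivariant bundles on flag varieties, on smooth projective spherical varieties, on smooth projective varieties with a torus action of complexity one, and on Hilbert schemes of points of smooth projective toric surfaces.
\item On these varieties it holds for all bundles with $H^1(\mathcal{E}nd\,E)=0$ (Corollary \ref{cor-rigid}).
\item The zero locus of any section of such an ample bundle satisfies the Lefschetz theorem for homotopy groups (Corollary \ref{cor-lef}).
\end{itemize}

We now state the results precisely. Varieties are over $\C$, and a \emph{metric} is a smooth positive definite Hermitian metric. It is convenient to work with the dual bundle $V=E^*$.

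\begin{DEFIN}
Let $h$ be a metric on a holomorphic bundle $V$ over a complex manifold $M$, with Chern curvature $\sum\Theta_{j\bar k}\,dz_j\wedge d\bar z_k$. For $\tau=\sum_j\partial_j\otimes v_j\in T_xM\otimes V_x$ put
$$Q_h(\tau)=-\sum_{j,k}h(\Theta_{j\bar k}v_j,v_k).$$
A bundle $E$ is \emph{Griffiths positive} if $V=E^*$ has a metric with $Q_h(\tau)>0$ for all nonzero decomposable tensors $\tau=\xi\otimes v$. It is \emph{dual Nakano positive} if $V$ has a metric with $Q_h(\tau)>0$ for all nonzero $\tau$.
\end{DEFIN}

Let an algebraic torus $T$ act on a smooth projective variety $X$, with fixed locus $X^T$.

\begin{THM}[Main theorem, first part]\label{th-1}
If $\dim X^T\le 1$, then every ample $T$-equivariant vector bundle on $X$ is dual Nakano positive, and hence Griffiths positive. In particular, this holds for ample toric vector bundles.
\end{THM}

\begin{THM}[Main theorem, second part]\label{th-2}
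For $X^T$ of any dimension, an ample $T$-equivariant vector bundle $E$ on $X$ is Griffiths positive (respectively dual Nakano positive) if and only if $E|_{X^T}$ is.
\end{THM}

Both follow from Theorem \ref{th-general}, which also allows singular varieties and real twists.

The metric is built one Bia\l ynicki-Birula cell at a time. Over a cell, $V$ has a weight filtration whose graded pieces are pulled back from the fixed locus. Ampleness forces the pulled back norms to decay at the boundary of the cell (Proposition \ref{prop-decay}). We add large multiples of these norms to correct the curvature on a compact part of the cell, and the decay lets us cut them off near the boundary (Proposition \ref{prop-fill}).

Several ingredients have precedents. In the toric case the weight filtration is Klyachko's, and the decay estimate is close to the extremal weight argument by which sections are produced in \cite{HMP}. Rescaling an extension to make it positive is a classical device, used on curves in \cite{Um}. The description of negative curvature in Section \ref{sec-levi} appears in \cite{Be, Ra}. Spreading positivity from a subvariety to a neighbourhood is familiar for K\"ahler forms, see \cite{DP}.

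Two questions are left for further study.
\begin{itemize}
\item Does every nef toric vector bundle have a Griffiths semipositive metric? Corollary \ref{cor-nef} gives an approximate one.
\item Can the metrics of Theorem \ref{th-1} be obtained from the equations of \cite{De}?
\end{itemize}

\medskip
\noindent{\bf Notation:}
\begin{itemize}
\item $\PP(U)$ is the space of lines in $U$, and likewise for bundles. Thus $E=V^*$ is ample when $\OO(1)$ is ample on $\PP(V)$.
\item For a line bundle $A$ and $s\in\R$, we say that $E\langle sA\rangle$ is ample if the class $\OO(1)+sA$ is ample on $\PP(V)$.
\item For a real form $\eta=i\sum\eta_{j\bar k}\,dz_j\wedge d\bar z_k$ and a Hermitian form $h$, we put $(\eta\otimes h)(\tau)=\sum\eta_{j\bar k}h(v_j,v_k)$. This is nonnegative when $\eta\ge0$ and $h\ge 0$.
\item For a bundle map $f:V\to W$, we write $f\tau$ for $(\mathrm{id}\otimes f)\tau$ and $f^*g$ for the form $g(f\,\cdot,f\,\cdot)$.
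\end{itemize}

\section{Preliminaries on torus actions}
\subsection{Bia\l ynicki-Birula cells}\label{sec-BB}
Let $Y$ be a smooth projective $T$-variety. By \cite{Su}, a normal projective $T$-variety embeds equivariantly in $\PP(U)$ for some representation $U$. Fix such an embedding of $Y$, and a Hermitian norm on $U$ for which the weight spaces are orthogonal. Let $A=\OO(1)|_Y$ and let $\omega=\dd\log|u|^2$ be the Fubini--Study form.

Choose a one-parameter subgroup $\C^*\to T$ that separates the weights of $U$. Its fixed locus in $Y$ is $Y^T$. From now on weights refer to this subgroup, and we write $t\cdot u=\sum_c t^cu_c$. The limit of $t\cdot[u]$ as $t\to0$ is $[u_c]$, where $c$ is the smallest weight with $u_c\ne0$.

By \cite{BB}, each connected component $F$ of $Y^T$ is smooth, and its \emph{cell}
$$M=\{x\in Y\mid \lim_{t\to0}t\cdot x\in F\}$$
is a smooth locally closed subvariety. Let $c$ be the weight with $F\subset\PP(U_c)$. On $M$ we have the holomorphic map $\pi:M\to F$ and the smooth function $\rho\ge 0$ given by
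$$\pi([u])=[u_c],\qquad \rho([u])=\log\frac{|u|^2}{|u_c|^2}.$$
They satisfy
\begin{equation}\label{eq-rho}
\dd\rho=\omega-\pi^*\omega .
\end{equation}

Let $[u]$ lie in the closure of $M$. Then $u$ has no component of weight less than $c$. If $u_c\ne0$ then $[u_c]\in F$, so $[u]\in M$. Otherwise $[u]$ lies in a cell of larger weight. This has two consequences. First, $\rho:M\to[0,\infty)$ is proper. Second, if the cells $M_1,\dots,M_l$ are listed in order of nonincreasing weight, then each $Z_j=M_1\cup\dots\cup M_j$ is closed. We put $Z_0=\emptyset$.

\subsection{The weight filtration}
Let $V$ be an equivariant vector bundle on $Y$, and let $V|_F=\bigoplus_aV^a$ be its weight decomposition. For $x\in M$ put
$$V^{\ge a}_x=\{v\in V_x\mid \lim_{t\to0}t^{-a}(t\cdot v)\text{ exists in }V\},$$
and denote the limit by $f_a(v)$.

\begin{lemma}\label{lem-filt}
The $V^{\ge a}$ form a finite decreasing filtration of $V|_M$ by subbundles. Each $f_a:V^{\ge a}\to\pi^*V^a$ is a surjective holomorphic bundle map with kernel $V^{\ge a+1}$.
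\end{lemma}
\begin{proof}
Let $y\in F$. On an invariant affine neighbourhood of $y$, lift a basis of weight vectors of $V_y$ to sections $e_i$ with $t\cdot e_i(x)=t^{a_i}e_i(t\cdot x)$. They form a frame on an invariant open set $O\ni y$, and $O$ contains $\pi^{-1}(O\cap F)$. There
$$t\cdot\sum_i v_ie_i(x)=\sum_i t^{a_i}v_ie_i(t\cdot x).$$
So $V^{\ge a}$ is spanned by the $e_i$ with $a_i\ge a$, and $f_a(v)=\sum_{a_i=a}v_ie_i(\pi(x))$.
\end{proof}

\section{Preliminaries on negatively curved metrics}
We treat the two kinds of positivity together. Throughout, \emph{admissible tensor} means either ``decomposable tensor'' or ``arbitrary tensor'', with the choice fixed once and for all. Inequalities between forms on $TM\otimes V$ are meant on admissible tensors.

Let $M$ be a complex manifold with a fixed smooth real $(1,1)$-form $\gamma$, and put
$$N_h=Q_h+\gamma\otimes h .$$
On a submanifold we use the restriction of $\gamma$. Theorems \ref{th-1} and \ref{th-2} need only $\gamma=0$. A metric $h$ is \emph{negative on} a subset $S\subset M$ if $N_h(\tau)>0$ for all $x\in S$ and all nonzero admissible $\tau\in T_xM\otimes V_x$. All tangent directions of $M$ count here, however small $S$ is.

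We use the following consequence of compactness twice.
\begin{equation}\label{eq-compact}
\parbox{0.85\textwidth}{If $p,q$ are continuous functions on a compact space, $q\ge0$, and $p>0$ on $\{q=0\}$, then $p+Cq>0$ for all large $C$.}
\end{equation}

\subsection{Sums of metrics}\label{sec-levi}
Take coordinates $z_1,\dots,z_n$ near $x$. For a tuple $\sigma=(\sigma_1,\dots,\sigma_n)$ of local holomorphic sections of $V$, with value $\tau=\sum\partial_j\otimes\sigma_j(x)$, put
$$L_h(\sigma)=\sum_{j,k}\partial_j\bar\partial_k\,h(\sigma_j,\sigma_k)(x)+(\gamma\otimes h)(\tau).$$
This makes sense for any smooth Hermitian form $h$, and it is linear in $h$. If $h$ is a metric with Chern connection $D$, then $\bar\partial_kD_j\sigma_j=-\Theta_{j\bar k}\sigma_j$, which gives
\begin{equation}\label{eq-levi}
L_h(\sigma)=\Big|\sum_jD_j\sigma_j(x)\Big|_h^2+N_h(\tau).
\end{equation}
Hence $N_h(\tau)$ is the minimum of $L_h(\sigma)$ over all tuples with value $\tau$.

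\begin{lemma}\label{lem-rules}
Let $h$ be a metric on $V$.
\begin{itemize}
\item[(a)] For a smooth real function $\varphi$, we have $N_{e^\varphi h}=e^\varphi(N_h+\dd\varphi\otimes h)$.
\item[(b)] For a subbundle $K\subset V$, we have $N_{h|_K}\ge N_h$ on $TM\otimes K$. For a submanifold $M'\subset M$, we have $N_{h|_{M'}}=N_h$ on $TM'\otimes V$.
\item[(c)] Let $f:V\to W$ be a holomorphic bundle map, $g$ a metric on $W$, and $\theta\ge0$ a smooth function. Put $\beta=2\theta\,\dd\theta-2i\partial\theta\wedge\bar\partial\theta$. Then
$$N_{h+\theta^2f^*g}(\tau)\ge N_h(\tau)+\theta^2N_g(f\tau)+(\beta\otimes g)(f\tau).$$
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is the formula for the curvature of a conformal change. In (b), the minimum for $K$ is taken over fewer tuples, and curvature commutes with restriction to a submanifold.

For (c), the identity $L_{h+f^*g}(\sigma)=L_h(\sigma)+L_g(f\sigma)$ gives the case $\theta=1$. On $\{\theta>0\}$ apply this case to the metric $\theta^2g$, and use (a) together with $\theta^2\,\dd\log\theta^2=\beta$. On the interior of $\{\theta=0\}$ the inequality is an equality. These two open sets have dense union, and both sides are continuous.
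\end{proof}

\begin{lemma}\label{lem-rescale}
Let $f:V\to W$ be a surjective holomorphic bundle map with kernel $K$, and let $h,g$ be metrics on $V,W$. If $h|_K$ and $g$ are negative on a compact set $B$, then $h+Cf^*g$ is negative on $B$ for all large $C$.
\end{lemma}
\begin{proof}
We may assume $\dim M>0$. Dividing $B$ into finitely many compact pieces, we may also assume that $B$ lies in a chart over which $V=K\oplus W$, both summands are trivial, and $f$ is the projection.

Expanding the derivatives shows that $L_h(\sigma)$ depends only on $x$, $\tau$ and $w=\sum_j\partial_j\sigma_j(x)$. Write it as $L_h(x;\tau,w)$. It is continuous, and is a Hermitian form in $(\tau,w)$. By \eqref{eq-levi}, a metric is negative at $x$ if and only if this form is positive on all pairs $(\tau,w)\neq0$ with $\tau$ admissible.

On the compact space of triples $(x,\tau,w)$ with $x\in B$, $\tau$ admissible and $|\tau|^2+|w|^2=1$, put
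$$p=L_h(x;\tau,w),\qquad q=L_g(x;f\tau,fw).$$
Then $q\ge0$. If $q=0$, then $\tau\in T_xM\otimes K_x$ and $w\in K_x$, so $p=L_{h|_K}(x;\tau,w)>0$. Since $L_{h+Cf^*g}=p+Cq$, the lemma follows from \eqref{eq-compact}.
\end{proof}

\subsection{Normal directions}
\begin{lemma}\label{lem-normal}
Let $h$ be a metric on a bundle $V$ over a complex manifold $Y$. Let $Z\subset Y$ be closed, let $M$ be a closed submanifold of $Y\setminus Z$, and let $S\subset M$ be closed. Assume that:
\begin{itemize}
\item[(1)] $h$ is negative on the complement in $S$ of a compact set;
\item[(2)] the bundle $V|_M$ over the manifold $M$ has a metric $h'$ that is negative on $S$ and equals $h$ outside a compact subset of $M$.
\end{itemize}
Then $V$ has a metric over $Y$ that is negative on $S$ and equals $h$ near $Z$.
\end{lemma}
\begin{proof}
By a partition of unity, $h'$ extends to a metric $h''$ over $Y$ that equals $h$ outside a compact subset of $Y\setminus Z$. By (1) there is a compact $B\subset S$ such that $h''$ is negative on $S\setminus B$.

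Cover $B$ by finitely many charts of $Y\setminus Z$, in each of which $M$ is the zero set of a tuple $w_i$ of coordinates. Choose smooth functions $\chi_i\ge0$, compactly supported in these charts, with $\sum\chi_i>0$ on $B$. Put $d=\sum\chi_i|w_i|^2$. Along $M$ we have $d=0$ and $\dd d\ge0$, and at points of $B$ the kernel of $\dd d$ is $TM$. By Lemma \ref{lem-rules}(a), at points of $M$,
$$N_{e^{Cd}h''}=N_{h''}+C\,\dd d\otimes h''.$$
Over $B$ the last term vanishes only on $TM\otimes V$, where $N_{h''}=N_{h'}$ is positive. Apply \eqref{eq-compact} to the admissible unit tensors over $B$. It shows that $e^{Cd}h''$ is negative on $B$ for large $C$. This metric is also negative on $S\setminus B$, and it equals $h$ near $Z$.
\end{proof}

\section{Positive metrics on equivariant vector bundles}
\subsection{A growth estimate}
We return to the notation of Section \ref{sec-BB}. Let $X\subset Y$ be a closed invariant subvariety, $E$ an equivariant bundle on $Y$, and $V=E^*$. The following is the only place where ampleness is used.

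\begin{proposition}\label{prop-decay}
Suppose that $E|_X\langle sA\rangle$ is ample, and let $h$ be any metric on $V$ over $Y$. There are constants $s'<s$ and $C_0$ such that, for every cell $M$, every $x\in X\cap M$ and every $v\in V_x^{\ge a}$,
$$|f_a(v)|_h^2\le C_0\,e^{s'\rho(x)}\,|v|_h^2 .$$
\end{proposition}
\begin{proof}
Since ampleness is an open condition, there are integers $k>0$ and $m$ such that $s'=m/k<s$ and $\mathcal L=\OO(k)\otimes A^m$ is very ample on $P=\PP(V|_X)$. Evaluation of sections gives an equivariant map
$$\iota:\mathcal L^{-1}\to U'=H^0(P,\mathcal L)^*,$$
which is linear and injective on each fiber. Give $U'$ a Hermitian norm with orthogonal weight spaces. For $x=[u]\in X$ and $0\neq v\in V_x$, the tensor $v^k\otimes u^m$ is a nonzero element of $\mathcal L^{-1}$. As $P$ is compact, there is a constant $C_1$ with
\begin{equation}\label{eq-compare}
C_1^{-1}|v|_h^k|u|^m\le|\iota(v^k\otimes u^m)|\le C_1|v|_h^k|u|^m .
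\end{equation}

Now let $x=[u]\in X\cap M$ and $v\in V^{\ge a}_x$. We may assume $f_a(v)\ne0$. As $t\to0$, we have $t^{-a}(t\cdot v)\to f_a(v)$ and $t^{-c}(t\cdot u)\to u_c$. Both limits are nonzero and lie over $\pi(x)\in X$. Hence
$$\lim_{t\to0}\;t^{-(ka+mc)}\;t\cdot\iota(v^k\otimes u^m)=\iota\big(f_a(v)^k\otimes u_c^m\big).$$
In a linear representation, a limit of this form is the component of weight $ka+mc$ of the original vector. Its norm is therefore at most $|\iota(v^k\otimes u^m)|$. By \eqref{eq-compare},
$$|f_a(v)|_h^k|u_c|^m\le C_1^2\,|v|_h^k|u|^m .$$
Raising this to the power $2/k$ gives the claim.
\end{proof}

\subsection{Correcting a metric on a compact set}
The next statement involves no group action. Fix a smooth nonincreasing function $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{proposition}\label{prop-fill}
Let $M$ be a complex manifold, $S\subset M$ a closed subset, and $\rho:M\to[0,\infty)$ a smooth proper function. Let $\eta$ be a positive $(1,1)$-form with
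$$-\eta\le\dd\rho\le\eta,\qquad i\partial\rho\wedge\bar\partial\rho\le\eta .$$
Let $V=V_0\supset V_1\supset\dots\supset V_m=0$ be holomorphic subbundles, with quotient maps $f_i:V_{i-1}\to V_{i-1}/V_i$. Suppose each quotient has a metric $g_i$ that is negative on $S$. Let $h$ be a metric on $V$, and suppose there are constants $\kappa,b,R_0>0$ such that on $S\cap\{\rho\ge R_0\}$:
\begin{itemize}
\item[(a)] $N_h\ge\kappa(1+\rho)^{-2}\,\eta\otimes h$;
\item[(b)] $f_i^*g_i\le e^{-b\rho}h$ on $V_{i-1}$, for all $i$.
\end{itemize}
Then $V$ has a metric that is negative on $S$ and equals $h$ outside a compact subset of $M$.
\end{proposition}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Put $K=V_1$. By Lemma \ref{lem-rules}(b), the metric $h|_K$ satisfies the hypotheses. So $K$ has a metric $h_K$ that is negative on $S$ and equals $h|_K$ outside a compact set. Using the smooth $h$-orthogonal decomposition $V=K\oplus K^\perp$, put $h'=h_K\oplus h|_{K^\perp}$.

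Choose $R_1\ge R_0$ with $h'=h$ on $\{\rho>R_1\}$, and let $B=S\cap\{\rho\le R_1\}$. This set is compact. By Lemma \ref{lem-rescale}, we can fix $C>0$ such that $h'+Cf_1^*g_1$ is negative on $B$. For $R>R_1$ put
$$\theta_R=\theta(\rho-R),\qquad h_R=h'+C\,\theta_R^2\,f_1^*g_1 .$$
Then $h_R=h$ outside a compact set. Near $B$ we have $h_R=h'+Cf_1^*g_1$, so $h_R$ is negative on $B$.

Near a point of $S\setminus B$ we have $h'=h$. Since $g_1$ is negative at that point, Lemma \ref{lem-rules}(c) gives
$$N_{h_R}(\tau)\ge N_h(\tau)+C\,(\beta_R\otimes g_1)(f_1\tau),\qquad
\beta_R=2\theta_R\,\dd\theta_R-2i\partial\theta_R\wedge\bar\partial\theta_R .$$
Outside $\{R\le\rho\le R+1\}$ we have $\beta_R=0$, so $h_R$ is negative there by (a). Inside this region, $\beta_R$ is a combination of $\dd\rho$ and $i\partial\rho\wedge\bar\partial\rho$ whose coefficients are bounded in terms of $\theta$ alone. Thus $\beta_R\ge-C_2\eta$ with $C_2$ independent of $R$, and (a) and (b) give
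$$N_{h_R}\ge\big(\kappa(R+2)^{-2}-CC_2e^{-bR}\big)\,\eta\otimes h .$$
The constant $C$ was chosen before $R$, so the coefficient is positive for large $R$.
\end{proof}

\subsection{Main theorems}
\begin{theorem}[Main theorem, general case]\label{th-general}
Let $Y$, $A$ and $\omega$ be as in Section \ref{sec-BB}, let $s\in\R$, and take $\gamma=s\omega$. Let $X\subset Y$ be a closed $T$-invariant subvariety, and let $E$ be a $T$-equivariant bundle on $Y$ such that $E|_X\langle sA\rangle$ is ample. If $V=E^*$ has a metric $h_0$ over $Y$ that is negative on $X^T$, then it has a metric over $Y$ that is negative on $X$.
\end{theorem}

\begin{proof}
We construct a metric negative on $X\cap Z_j$ by induction on $j$. For $j=0$ any metric will do. Suppose that $h$ is negative on $X\cap Z_{j-1}$. Write $M=M_j$ and $S=X\cap M$, and let $F,\pi,\rho$ be as in Section \ref{sec-BB}.

By compactness, there are $\varepsilon>0$ and an open set $\Omega\supset X\cap Z_{j-1}$ of $Y$ on which
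$$N_h\ge2\varepsilon\,\omega\otimes h.$$
The set $S\setminus\Omega=(X\cap Z_j)\setminus\Omega$ is compact. Hence $S\cap\{\rho\ge R_0\}\subset\Omega$ for some $R_0>0$. Steps 1 to 3 take place on the manifold $M$.

\smallskip
\textbf{Step 1: metrics on the graded pieces.} Let $g^a$ be the restriction of $h_0$ to the subbundle $V^a$ of $V|_F$. By Lemma \ref{lem-rules}(b), it is negative on the compact set $X\cap F$. Take $s'$ from Proposition \ref{prop-decay}, and choose $0<\delta<s-s'$ such that $N_{g^a}\ge\delta\,\omega\otimes g^a$ on $X\cap F$ for all $a$. Put
$$g_a=e^{(\delta-s)\rho}\,\pi^*g^a .$$
Curvature commutes with pullback, so \eqref{eq-rho} gives
$$N_{\pi^*g^a}(\tau)=N_{g^a}(\pi_*\tau)+s\,(\dd\rho\otimes\pi^*g^a)(\tau).$$
Since $\pi(S)\subset X\cap F$, Lemma \ref{lem-rules}(a) shows that on $S$
$$N_{g_a}\ge\big(\delta\,\pi^*\omega+\delta\,\dd\rho\big)\otimes g_a=\delta\,\omega\otimes g_a .$$
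Thus $g_a$ is negative on $S$. Put $2b=s-s'-\delta>0$. The metrics $h_0$ and $h$ are comparable on the compact manifold $Y$, so Proposition \ref{prop-decay} gives a constant $C_3$ with
\begin{equation}\label{eq-small}
f_a^*g_a\le C_3\,e^{-2b\rho}\,h\qquad\text{on }V^{\ge a}|_S .
\end{equation}

\smallskip
\textbf{Step 2: correcting the metric over the cell.} Let $\psi$ be a smooth concave function on $[0,\infty)$ with $0\le\psi'\le\varepsilon$, and put $h_\psi=e^{-\psi(\rho)}h$. By Lemma \ref{lem-rules}(a) and \eqref{eq-rho}, on $M\cap\Omega$ we have
\begin{equation}\label{eq-psi}
N_{h_\psi}\ge\big(\varepsilon\,\omega+\psi'(\rho)\,\pi^*\omega-\psi''(\rho)\,i\partial\rho\wedge\bar\partial\rho\big)\otimes h_\psi .
\end{equation}
In particular, $h_\psi$ is negative on $M\cap\Omega$ for every such $\psi$. Now take
$$\psi(r)=\varepsilon\log(1+r),\qquad \eta=\omega+\pi^*\omega+i\partial\rho\wedge\bar\partial\rho .$$
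We apply Proposition \ref{prop-fill} to $h_\psi$, the filtration of Lemma \ref{lem-filt}, and the metrics $g_a$. The conditions on $\eta$ follow from \eqref{eq-rho}. Condition (a) holds with $\kappa=\varepsilon$ by \eqref{eq-psi}. Condition (b) holds after increasing $R_0$, by \eqref{eq-small} and the equality $h=(1+\rho)^\varepsilon h_\psi$. We obtain a metric $h_1$ on $V|_M$ that is negative on $S$ and equals $h_\psi$ on $\{\rho>R\}$, for some $R\ge R_0$.

\smallskip
\textbf{Step 3: removing the conformal factor near the boundary.} Define $\psi_1$ by $\psi_1(0)=0$ and
$$\psi_1'(r)=\theta(r-R-1)\,\psi'(r).$$
Then $\psi_1$ is concave and $0\le\psi_1'\le\varepsilon$. It equals $\psi$ on $[0,R+1]$ and is a constant $\psi_\infty$ on $[R+2,\infty)$. Put
$$h'=e^{\psi_\infty+\psi(\rho)-\psi_1(\rho)}\,h_1 .$$
On $\{\rho<R+1\}$ this is a constant multiple of $h_1$. On $\{\rho>R\}$ it is a constant multiple of $h_{\psi_1}$, which is negative at the points of $S$ there by \eqref{eq-psi}. So $h'$ is negative on $S$. Moreover $h'=h$ on $\{\rho\ge R+2\}$.

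\smallskip
\textbf{Step 4: returning to $Y$.} The cell $M$ is a closed submanifold of $Y\setminus Z_{j-1}$, and $h$ is negative on $S$ outside the compact set $S\setminus\Omega$. Lemma \ref{lem-normal} therefore gives a metric over $Y$ that is negative on $S$ and equals $h$ near $Z_{j-1}$. This metric is negative on $X\cap Z_j$, which completes the induction.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{th-1} and \ref{th-2}]
Take $Y=X$ and $s=0$. Both kinds of positivity pass to submanifolds, which gives one direction of Theorem \ref{th-2}. Conversely, suppose that $V|_{X^T}$ has a negative metric. Apply Lemma \ref{lem-normal} with $Z=\emptyset$, $M=S=X^T$ and any $h$. As $X^T$ is compact, its hypotheses hold, and we get a metric over $X$ that is negative on $X^T$. Theorem \ref{th-general} now gives Theorem \ref{th-2}.

For Theorem \ref{th-1}, recall that an ample bundle on a smooth projective curve is Griffiths positive \cite{Um, CF}. On a curve every tensor is decomposable, and on a point there is no condition. Hence $E|_{X^T}$ is dual Nakano positive, and Theorem \ref{th-2} applies.
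\end{proof}

\begin{remark}
Since $L_h$ is linear in $h$, an average of negative metrics is negative. The metrics above can therefore be chosen invariant under the maximal compact subgroup of $T$.
\end{remark}

\section{Applications and examples}
We first use the extra generality of Theorem \ref{th-general}. The following applies to every projective toric variety, whatever its singularities.

\begin{corollary}
Let $X$ be a normal projective $T$-variety with $X^T$ finite, and let $E$ be an ample equivariant bundle on $X$. Then $X$ embeds in a smooth projective variety $Y$ so that $E$ extends to $Y$ and is dual Nakano positive on an analytic neighbourhood of $X$.
\end{corollary}
\begin{proof}
Embed $X$ equivariantly in some $\PP(U_0)$, and choose $q$ such that $E(q)$ is globally generated. Let $G$ be the Grassmannian of quotients of $H^0(X,E(q))$ of dimension $\operatorname{rank}E$, with universal quotient $\mathcal Q$. Then $X$ embeds equivariantly in $Y=\PP(U_0)\times G$, and $E$ is the restriction of $\OO(-q)\boxtimes\mathcal Q$. Lemma \ref{lem-normal} provides a metric on the dual bundle that is negative on the finite set $X^T$. Apply Theorem \ref{th-general} with $s=0$, and note that negativity is an open condition.
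\end{proof}

Demailly, Peternell and Schneider \cite{DPS} characterize nef bundles by almost semipositive metrics on their high symmetric powers. In our setting the bundle itself has such metrics.

\begin{corollary}\label{cor-nef}
Let $E$ be a nef equivariant bundle on a smooth projective $T$-variety $X$ with $X^T$ finite. For every $s>0$, the bundle $E^*$ has a metric $h$ with $Q_h\ge-s\,\omega\otimes h$ on all tensors.
\end{corollary}
\begin{proof}
The twist $E\langle sA\rangle$ is ample, and Lemma \ref{lem-normal} provides a metric that is negative on $X^T$. Apply Theorem \ref{th-general} with $Y=X$.
\end{proof}

In the next two statements, $X$ is a smooth projective $T$-variety of dimension $n$ with $\dim X^T\le1$. All the varieties in the first item of the list in the Introduction are of this kind.

\begin{corollary}\label{cor-rigid}
An ample vector bundle $E$ on $X$ with $H^1(X,\mathcal{E}nd\,E)=0$ is dual Nakano positive.
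\end{corollary}
\begin{proof}
By rigidity, $t^*E\cong E$ for $t$ near the identity, and hence for all $t\in T$. The automorphisms of $E$ covering elements of $T$ then form a linear algebraic group, an extension of $T$ by $\operatorname{Aut}(E)$. A maximal torus $T'$ of this group maps onto $T$. The bundle $E$ is $T'$-equivariant and $X^{T'}=X^T$, so Theorem \ref{th-1} applies.
\end{proof}

For sections of ample bundles, the Lefschetz theorem in homology is due to Sommese (see \cite[Section 7.1]{La}). With a positive metric at hand, the classical Morse theory argument gives it in homotopy as well.

\begin{corollary}\label{cor-lef}
Let $E$ be an ample equivariant bundle of rank $r$ on $X$. Let $Z$ be the zero locus of any section $\sigma$ of $E$, not necessarily an eigensection. Then the pair $(X,Z)$ is $(n-r)$-connected.
\end{corollary}
\begin{proof}
Give $E$ a Griffiths positive metric, with connection $D$ and curvature $\Theta$. On $X\setminus Z$, the Levi form of $\varphi=\log|\sigma|^2$ at a tangent vector $\xi$ is
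$$\frac{|D_\xi\sigma|^2|\sigma|^2-|\langle D_\xi\sigma,\sigma\rangle|^2}{|\sigma|^4}-\frac{\langle\Theta_{\xi\bar\xi}\sigma,\sigma\rangle}{|\sigma|^2}.$$
It is negative definite on the subspace $\{\xi\mid D_\xi\sigma\in\C\sigma\}$, which has complex dimension at least $n-r+1$. Let $-R$ be a regular value of $\varphi$. After a $C^2$-small perturbation supported in $\{\varphi>-R\}$, all critical points in that region are nondegenerate, of index at least $n-r+1$. So, up to homotopy, $X$ is obtained from $\{|\sigma|^2\le e^{-R}\}$ by attaching cells of dimension at least $n-r+1$. For large $R$, this set lies in a neighbourhood that deformation retracts onto $Z$.
\end{proof}

\begin{example}
The ample toric bundles of \cite{DJS} that are not globally generated are dual Nakano positive by Theorem \ref{th-1}. On the other hand, dual Nakano positivity cannot be replaced by Nakano positivity in that theorem. For $n\ge2$ the tangent bundle of $\PP^n$ is ample and toric, while
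$$H^{n-1}(\PP^n,K_{\PP^n}\otimes T_{\PP^n})=H^{n-1}(\PP^n,\Omega^{n-1})\ne0.$$
By Nakano's vanishing theorem it has no Nakano positive metric.
\end{example}

\end{document}
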